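\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amsfonts,amssymb,mathtools}
\usepackage{enumerate}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{subsection}

\def\lie#1{\mathfrak{#1}}
\def\endd{\hfill$\diamond$}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\dimv}{\mathbf{dim}}

\begin{document}

\title[Outer Multiplicities and Saturation Factors]{Nonvanishing of Outer Multiplicities,\\ Narrow Preprojective Modules,\\ and Saturation Factors for Kac-Moody Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every symmetrizable Kac-Moody algebra has a saturation factor. That is, there is an integer $d$, depending only on the algebra, such that $V(d\nu)$ occurs in $V(d\lambda)\otimes V(d\mu)$ whenever $\lambda+\mu-\nu$ lies in the root lattice and $V(N\nu)$ occurs in $V(N\lambda)\otimes V(N\mu)$ for some $N\ge1$. This was known in finite type, in untwisted affine type, and for $A_2^{(2)}$. For indecomposable symmetric Cartan matrices of indefinite type we prove more. If $V(\lambda)$ and $V(\mu)$ are infinite-dimensional and the Horn-type inequalities of Schubert calculus hold with a margin depending only on the algebra, then $V(\nu)$ itself occurs in $V(\lambda)\otimes V(\mu)$. The highest-weight vectors are built from long modules of bounded width over a preprojective algebra.
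\end{abstract}

\maketitle

\section{Introduction}

A rule for computing a multiplicity does not always tell us whether that multiplicity is zero. This is the situation for the outer multiplicities
\begin{equation*}
[V(\lambda)\otimes V(\mu):V(\nu)]\in\mathbb Z_{\ge0}
\end{equation*}
of integrable highest-weight modules over a symmetrizable Kac-Moody algebra $\lie g$. Littelmann's paths \cite{lit} compute all of them. For $\lie g$ simply laced affine and $\lambda=\Lambda_0$, Jakeli\'c and Moura \cite{jm} expressed them through Demazure flags. For two fundamental modules in affine type $A$, Estivalez and Moura \cite{em} turned that expression into a count of multipartitions,
\begin{equation}\tag{1}\label{e:em}
[V(\Lambda_0)\otimes V(\Lambda_i):V(\nu)]=\sum_{\eta}\rho_{\boldsymbol\eta_0}(f_{i,\nu}(\eta)),
\end{equation}
where $\eta$ runs over part of a Weyl group orbit and $f_{i,\nu}$ is quadratic. From \eqref{e:em} one can read off which summands occur. They raise the problem of treating other types and more general tensor products. We study the qualitative side of this problem, for arbitrary $\lie g$ and arbitrary highest weights: which outer multiplicities are nonzero?

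Schubert calculus gives necessary conditions. Let $n^w_{u,v}$ be the structure constants of the cohomology of the flag variety. For $p=(\lambda,\mu,\nu)$ with $\lambda+\mu-\nu$ in the root lattice $Q$, set
\begin{equation}\tag{2}\label{e:margin}
m_i(p)=\inf\left\{(u^{-1}\lambda+v^{-1}\mu-w^{-1}\nu)_i:\ n^w_{u,v}\neq0\right\},
\end{equation}
where $\beta_i$ is the coefficient of the simple root $\alpha_i$ in $\beta$. Brown and Kumar \cite{brk} proved that all $m_i(p)$ are nonnegative if $V(\nu)$ occurs. Converses are known in finite type \cite{bs,bek} and, at positive levels, in untwisted affine type \cite{res}; see also \cite{kr}. They only give a nonzero multiplicity for some unspecified multiple $Np$. To control this multiple one needs a \emph{saturation factor}, namely, an integer $d\ge1$ such that
\begin{equation}\tag{3}\label{e:sat}
[V(N\lambda)\otimes V(N\mu):V(N\nu)]\ne0\quad\Rightarrow\quad [V(d\lambda)\otimes V(d\mu):V(d\nu)]\neq0
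\end{equation}
for all $N\ge1$ and all dominant integral $\lambda,\mu,\nu$ with $\lambda+\mu-\nu\in Q$.

In finite type, such a $d$ exists because the triples with nonzero multiplicity form a finitely generated semigroup \cite{ela}. Explicit values were found by Kapovich and Millson \cite{km}, and one can take $d=1$ in type $A$ \cite{kt} and in type $D$ \cite{oai}. Finite generation fails already in affine type. There, saturation factors were obtained by Brown and Kumar \cite{brk} for $A_1^{(1)}$ and $A_2^{(2)}$, and by Ressayre \cite{res} for all untwisted types. These results use the coset action of the Virasoro algebra, which produces new summands $V(\nu-k\delta)$ from a given one. No such action is known in indefinite type. Special families of summands have been constructed in that setting \cite{kum88,mat,bp}, but we know of no indefinite algebra for which a saturation factor had been shown to exist.

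Our main result, Theorem \ref{t:sat}, says that \emph{every symmetrizable Kac-Moody algebra has a saturation factor}. It is deduced from a sharper statement, Theorem \ref{t:margin}, about indecomposable symmetric Cartan matrices of indefinite type. For each of these there is a constant $m_*$ such that
\begin{equation}\tag{4}\label{e:main}
m_i(p)\ge m_*\ \text{ for all } i\quad\Rightarrow\quad [V(\lambda)\otimes V(\mu):V(\nu)]\ne0,
\end{equation}
unless $V(\lambda)$ or $V(\mu)$ is one-dimensional. There is no dilation in \eqref{e:main}, and the weights may lie on walls of the dominant chamber. Thus, the inequalities decide whether the multiplicity itself vanishes, except when $0\le\min_i m_i(p)<m_*$.

The proof of \eqref{e:main} has two parts. First, we attach to $p$ a canonical parabolic subgroup, in the spirit of Kempf's instability theory \cite{kem}. It splits $p$ into a triple for a Levi subalgebra of finite type and a vector $\gamma$ in the imaginary cone. Second, we realize $\gamma$ by a long graded module of bounded width over the preprojective algebra, and we glue a module representing the Levi triple into its middle. The gluing is unobstructed because the long module has no endomorphisms of very negative degree. This construction takes the place of the Virasoro action. Nonsymmetric Cartan matrices are then reached by folding, following an idea of Hong and Shen \cite{hs}.

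Let us also say what is not done here. The finite and untwisted affine cases are inputs to our induction, and we do not improve the factors known for them. We have not tried to compute $d$ or $m_*$, and Example \ref{ex:rank2} shows that they cannot be taken equal to $1$ in general. We do not know whether \eqref{e:main} holds in all affine types or for nonsymmetric indefinite matrices.

Section \ref{s:pre} introduces the modules over preprojective algebras that we need and ends with the statement of the gluing result, Theorem \ref{t:glue}. Section \ref{s:out} reviews multiplicity spaces and Schubert calculus and states the main theorems. Theorem \ref{t:glue} is proved in Section \ref{s:narrow}. The canonical parabolic subgroup and the proofs of the main theorems occupy Section \ref{s:proofs}.

\section{Weights and Preprojective Modules}\label{s:pre}

We work over $\mathbb C$ and write $\hom$ and $\ext^k$ for the dimensions of $\Hom$ and $\Ext^k$. A statement that is proved later, or an example, is closed by $\diamond$. A result quoted without proof is closed by \qedsymbol.

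\subsection{Cartan Data}
Let $A=(a_{ij})_{i,j\in I}$ be a symmetrizable generalized Cartan matrix and let $\lie g=\lie n^-\oplus\lie h\oplus\lie n$ be its Kac-Moody algebra. We denote by $\alpha_i$, $h_i$, and $e_i$ the simple roots, the simple coroots, and the generators of $\lie n$, so that $\alpha_j(h_i)=a_{ij}$. Let $P\supseteq Q$ be the weight and root lattices, $P^+$ the set of dominant weights, and $W$ the Weyl group with its Bruhat order. Choose real $x_i\in\lie h$ with $\alpha_j(x_i)=\delta_{ij}$. For $\beta\in\mathbb RQ$ we set $\beta_i=\beta(x_i)$, and $\beta\ge0$ means that all $\beta_i\ge0$. If $\lambda$ is a real dominant weight, then
\begin{equation}\label{e:bruhat}
w\le w'\quad\Rightarrow\quad w\lambda-w'\lambda\ge0,
\end{equation}
and similarly for coweights. For $J\subseteq I$, let $W_J$ and $Q_J$ be the corresponding subgroups and let $W^J$ be the set of shortest representatives of $W/W_J$. We put $\lambda|_J=(\lambda(h_j))_{j\in J}$ and say that $J$ is of finite type if $W_J$ is finite.

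Consider the rational polyhedral cone
\begin{equation*}
K=\{\gamma\in\mathbb RQ:\ \gamma\ge0\ \text{ and }\ \gamma(h_i)\le0\text{ for all }i\in I\}.
\end{equation*}
By \eqref{e:bruhat},
\begin{equation}\label{e:K}
w\gamma\ge\gamma\quad\text{for all}\quad w\in W,\ \gamma\in K.
\end{equation}
We call $A$ \emph{wild} if it is symmetric, indecomposable, and of indefinite type. In that case, by \cite[Theorem 4.3]{kac}, no nonzero element of $K$ vanishes on all the $h_i$, and we can fix $\gamma^\circ\in Q$ with
\begin{equation*}
\gamma^\circ_i>0>\gamma^\circ(h_i)\quad\text{for all}\quad i\in I.
\end{equation*}
For the rest of this section $A$ is wild. The invariant form is normalized by $(\lambda,\alpha_i)=\lambda(h_i)$.

\subsection{Homological Background}
Let $\Pi=\bigoplus_{n\ge0}\Pi_n$ be the preprojective algebra of a quiver with Cartan matrix $A$, graded by path length. A $\Pi$-module is a space $M=\bigoplus_{i\in I}M(i)$ with a family $x=(x_a)$ of maps, indexed by the arrows of the double quiver, such that
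\begin{equation*}
r(x):=\sum_a\,(x_ax_{a^*}-x_{a^*}x_a)=0.
\end{equation*}
Here the sum is over the arrows of the original quiver. If $M$ is finite-dimensional, we set $\dimv M=\sum_i\dim M(i)\,\alpha_i$. Let $S_i$ be the module with dimension vector $\alpha_i$. By a nilpotent module we mean a finite-dimensional module whose composition factors are among the $S_i$. Exchanging $a$ and $a^*$ is an anti-automorphism of $\Pi$, so the dual $M^*$ is again a module.

For $M$ finite-dimensional, $\Ext^\bullet(M,N)$ is the cohomology of the standard complex $\mathcal C^\bullet(M,N)$:
\begin{equation*}
\bigoplus_i\Hom(M(i),N(i))\to\bigoplus_{a:i\to j}\Hom(M(i),N(j))\to\bigoplus_i\Hom(M(i),N(i)).
\end{equation*}
When $M=N$, the second map is the differential of $r$. If $N$ is also finite-dimensional, the trace identifies the dual of this complex with $\mathcal C^{2-\bullet}(N,M)$. Hence $\Ext^2(M,N)\cong\Hom(N,M)^*$ and
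\begin{equation}\label{e:cb}
\hom(M,N)-\ext^1(M,N)+\hom(N,M)=(\dimv M,\dimv N).
\end{equation}
See \cite[Lemma 1]{cb00}, \cite[Section 4]{bkt}, and \cite{ee}.

For $\Lambda\in P^+$, let $E(\Lambda)$ be the direct sum, over $i\in I$, of $\Lambda(h_i)$ copies of the graded dual of the projective module at $i$. For nilpotent $V$ we have $\hom(V,E(\Lambda))=(\Lambda,\dimv V)$, and the higher $\Ext$ groups vanish. Therefore, for a finite-dimensional submodule $N\subseteq E(\Lambda)$, the long exact sequence and \eqref{e:cb} give
\begin{equation}\label{e:quot}
\begin{aligned}
\Ext^1(V,E(\Lambda)/N)&\cong\Hom(N,V)^*,\\
\hom(V,E(\Lambda)/N)&=(\Lambda-\dimv N,\dimv V)+\hom(N,V).
\end{aligned}
\end{equation}
The isomorphism is natural in $V$.

\subsection{A Two-Sided Embedding Problem}
The modules in the next lemma are well known \cite{bk,st}. We include the short proof.

\begin{lem}\label{l:extremal}
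Let $\Lambda\in P^+$ and $\lambda\in W\Lambda$. There is a unique submodule $N(\lambda)\subseteq E(\Lambda)$ of dimension vector $\Lambda-\lambda$. The quotient $E(\lambda):=E(\Lambda)/N(\lambda)$ has the following properties.
\begin{enumerate}[(a)]
\item $\Hom(N(\lambda),E(\lambda))=0$.
\item Every quotient $V$ of $N(\lambda)$ satisfies $(\lambda,\dimv V)\le0$. If $\lambda(h_j)\ge0$, then $\Hom(N(\lambda),S_j)=0$.
\item Among nilpotent modules of a given dimension vector, the existence of an embedding in $E(\lambda)$ is a Zariski open condition.
\end{enumerate}
\end{lem}

\begin{proof}
If $N\subseteq E(\Lambda)$ has dimension vector $\Lambda-\lambda$ and $\lambda(h_i)>0$, then \eqref{e:quot} gives $\hom(S_i,E(\Lambda)/N)\ge\lambda(h_i)$. So $N$ lies in a submodule of dimension vector $\Lambda-s_i\lambda$, and existence follows by induction.

Suppose $N$ and $N'$ both have dimension vector $\beta=\Lambda-\lambda$. Since $(\beta,\beta)=2(\Lambda,\beta)$, \eqref{e:cb} gives $\hom(N,N')+\hom(N',N)\ge2(\Lambda,\beta)$. Each term is at most $(\Lambda,\beta)$, so both equal $(\Lambda,\beta)$. Thus every map $N'\to E(\Lambda)$ lands in $N$, and $N'=N$. Taking $V=N$ in \eqref{e:quot} proves (a). If $V$ is a quotient of $N(\lambda)$, then (a) and \eqref{e:quot} give $(\lambda,\dimv V)=-\hom(N(\lambda),V)$, which proves (b).

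A map from a nilpotent module $V$ of dimension $n$ lands in the finite-dimensional part of $E(\lambda)$ killed by $\Pi_n$. So $\Hom(V,E(\lambda))$ is the kernel of a matrix depending algebraically on $V$. By \eqref{e:quot} and (a), its dimension takes the least possible value $(\lambda,\dimv V)$ when $V$ embeds in $E(\lambda)$. Near such a point the kernels form a vector bundle, and (c) follows.
\end{proof}

By uniqueness, $N(\lambda)$ and $E(\lambda)$ are graded. Let $\mathcal P$ be the set of elements of $WP^+$ which are not $W$-invariant. The following theorem produces modules that embed in $E(\lambda)$ and whose duals embed in $E(\mu)$. The essential point is that $\kappa_0$ does not depend on $\lambda$ and $\mu$.

\begin{thm}\label{t:glue}
Let $A$ be wild and let $J\subseteq I$ be of finite type. There exist $\kappa_0\in Q$ and $\epsilon\in\mathbb Z^J$ with the following property. Let $\lambda,\mu\in\mathcal P$ satisfy $\lambda|_J,\mu|_J\in\mathbb Z_{\ge0}^J$, let $\kappa_1,\kappa_2\in Q\cap(\kappa_0+K)$, and let $R$ be a nilpotent module supported on $J$ such that
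\begin{equation}\label{e:R}
\hom(S_j,R)\le(\lambda-\kappa_1)(h_j)+\epsilon_j,\qquad \hom(R,S_j)\le(\mu-\kappa_2)(h_j)-\epsilon_j
\end{equation}
for all $j\in J$. Then there is a nilpotent module $M$ with
\begin{equation*}
\dimv M=\kappa_1+\kappa_2+\dimv R,\qquad M\hookrightarrow E(\lambda),\qquad M^*\hookrightarrow E(\mu).
\end{equation*}
\endd
\end{thm}

\section{Outer Multiplicities and Saturation}\label{s:out}

In this section $A$ is any symmetrizable generalized Cartan matrix. A \emph{triple} is an element $p=(\lambda,\mu,\nu)\in(P^+)^3$ with $\lambda+\mu-\nu\in Q$. Its multiplicity is $[V(\lambda)\otimes V(\mu):V(\nu)]$, and $\mathcal S$ denotes the set of triples of nonzero multiplicity.

\subsection{Multiplicity Spaces}\label{ss:mult}
Let $G$ be the Kac-Moody group of \cite[Chapter 6]{kum}, with opposite Borel subgroups $B=TU$ and $B^-$. The group $U$ is pro-unipotent. Its coordinate ring $\mathbb C[U]=\bigoplus_{\beta\ge0}\mathbb C[U]_\beta$ is a polynomial ring, dual to the enveloping algebra of $\lie n$. For $f\in\mathbb C[U]$ set
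\begin{equation*}
\check f(g)=f(g^{-1})\quad\text{and}\quad (\partial_if)(g)=\tfrac{d}{dt}f(\exp(te_i)g)\big|_{t=0}.
\end{equation*}
We fix representatives $\dot w\in G$ of the elements of $W$ and highest-weight vectors $v_\lambda\in V(\lambda)$. On each $V(\lambda)$, let $\xi$ be the linear form giving the coefficient of $v_\lambda$.

For $\lambda\in P^+$ and $u\in W$, let $\mathcal T(u^{-1}\lambda)\subseteq\mathbb C[U]$ be the space of functions $g\mapsto\xi(\dot ugy)$ with $y\in V(\lambda)$. It is stable under right translations. For $\lambda',\mu'\in WP^+$ and $\beta\in Q$, define
\begin{equation*}
\mathcal H(\lambda',\mu',\beta)=\{f\in\mathbb C[U]_\beta:\ f\in\mathcal T(\lambda'),\ \check f\in\mathcal T(\mu')\}.
\end{equation*}
The two conditions together say that $(g_1,g_2)\mapsto f(g_1g_2^{-1})$ belongs to $\mathcal T(\lambda')\otimes\mathcal T(\mu')$. For dominant $\lambda$, the presentation of $V(\lambda)$ gives
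\begin{equation}\label{e:T}
V(\lambda)\cong\mathcal T(\lambda)=\{f:\ \partial_i^{\lambda(h_i)+1}f=0\text{ for all }i\in I\}.
\end{equation}
Taking $U$-invariants in $V(\lambda)\otimes V(\mu)$, we get
\begin{equation}\label{e:H}
[V(\lambda)\otimes V(\mu):V(\nu)]=\dim\mathcal H(\lambda,\mu,\lambda+\mu-\nu).
\end{equation}
Thus the multiplicity depends only on $\lambda|_I$, $\mu|_I$, and $\lambda+\mu-\nu$, and it is multiplicative over the components of the Dynkin diagram. Multiplying functions shows that $\mathcal S$ is a semigroup. In particular, a multiple of a saturation factor is a saturation factor.

We recall some facts on the dual canonical basis $\{f_b:b\in\mathcal B(\infty)\}$ of $\mathbb C[U]$ \cite{kas,lus}. The highest power of $\partial_i$ which does not kill $f_b$ is $\partial_i^{\varepsilon_i(b)}$, and it sends $f_b$ to a multiple of $f_{b'}$, where $b'=\tilde e_i^{\,\varepsilon_i(b)}b$. The space in \eqref{e:H} is spanned by the $f_b$ with $b$ in
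\begin{equation*}
\mathcal B(p)=\{b\in\mathcal B(\infty)_{\nu-\lambda-\mu}:\ \varepsilon_i(b)\le\lambda(h_i),\ \varepsilon_i^*(b)\le\mu(h_i)\text{ for all }i\}.
\end{equation*}
If $A$ is symmetric, the geometric realization of $\mathcal B(\infty)$ \cite{ks} shows that $p\in\mathcal S$ if and only if the preprojective algebra has a nilpotent module $M$ with
\begin{equation}\label{e:ks}
\dimv M=\lambda+\mu-\nu,\qquad\hom(S_i,M)\le\lambda(h_i),\qquad\hom(M,S_i)\le\mu(h_i)
\end{equation}
for all $i\in I$.

\subsection{Schubert Calculus and Inequalities}\label{ss:schubert}
Consider the cells $C_w=B\dot wB/B$ and $C^w=B^-\dot wB/B$ of $G/B$, with closures $X_w$ and $X^w$. The numbers $n^w_{u,v}$ are the structure constants of $H^*(G/B,\mathbb Z)$ in the basis dual to the classes $[X_w]$. Given $k=(k_1,k_2)\in U^2$, we say that $z\in G/B$ has \emph{position} $(u,v,w)$ if
\begin{equation*}
z\in k_1^{-1}C^u\cap k_2^{-1}C^v\cap C_w.
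\end{equation*}
The group $U$ acts transitively on $C_w$ through a finite-dimensional quotient, so Kleiman's theorem applies. Together with \cite[Section 4]{res}, it gives the following.

\begin{prop}\label{p:kleiman}
For $u,v,w\in W$ there is a nonzero polynomial $\Delta\in\mathbb C[U^2]$ such that the following holds when $\Delta(k)\neq0$. The set of points of position $(u,v,w)$ is dense in $k_1^{-1}X^u\cap k_2^{-1}X^v\cap C_w$, and it is empty or of pure dimension $\ell(w)-\ell(u)-\ell(v)$. If $\ell(w)=\ell(u)+\ell(v)$, it has exactly $n^w_{u,v}$ elements.\qed
\end{prop}

We use the definition \eqref{e:margin} of $m_i(p)$ for all real dominant $p$ with $\lambda+\mu-\nu\in\mathbb RQ$. The known results that we need are collected here.

\begin{thm}\label{t:known}\hfill
\begin{enumerate}[(a)]
\item \cite[Theorem 1.1]{brk} If $Np\in\mathcal S$ for some $N\ge1$, then $m_i(p)\ge0$ for all $i$.
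\item \cite[Theorem 2]{res} Let $A$ be indecomposable, $J=I\setminus\{i\}$, and $u,v,w\in W^J$ with $n^w_{u,v}=1$. If $(u^{-1}\lambda+v^{-1}\mu-w^{-1}\nu)_i=0$, the multiplicity of $p$ equals that of $(u^{-1}\lambda,v^{-1}\mu,w^{-1}\nu)$ for the Levi subalgebra attached to $J$.
\item \cite{ela,bs} In finite type, $\mathcal S$ is finitely generated. The real cone it spans consists of the real dominant $p$ with $m_i(p)\ge0$ for all $i$.
\item \cite{km}, \cite[Theorem 3]{res} Saturation factors exist in finite type and in untwisted affine type.\qed
\end{enumerate}
\end{thm}

\subsection{Nonvanishing Theorems}
We now state the main results.

\begin{thm}\label{t:sat}
For every symmetrizable generalized Cartan matrix there is an integer $d\ge1$ such that $dp\in\mathcal S$ for every triple $p$ having a positive multiple in $\mathcal S$.\endd
\end{thm}

\begin{thm}\label{t:margin}
If $A$ is wild, there is an integer $m_*\ge1$ with the following property. If $p=(\lambda,\mu,\nu)$ is a triple, neither $\lambda$ nor $\mu$ is $W$-invariant, and $m_i(p)\ge m_*$ for all $i\in I$, then $p\in\mathcal S$.\endd
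\end{thm}

The next statement is a counterpart of the strings of summands $V(\nu-k\delta)$ in affine type.

\begin{cor}
Let $A$ be wild and let $(\lambda,\mu,\nu)$ be a triple with a positive multiple in $\mathcal S$, where $\lambda$ and $\mu$ are not $W$-invariant. Then $V(\nu-\gamma)$ occurs in $V(\lambda)\otimes V(\mu)$ for every $\gamma\in K\cap Q$ whose coordinates are all at least $m_*$.
\end{cor}

\begin{proof}
By Theorem \ref{t:known}(a) and \eqref{e:K}, we have $m_i(\lambda,\mu,\nu-\gamma)\ge\gamma_i$.
\end{proof}

\begin{ex}\label{ex:rank2}
Let $I=\{1,2\}$ and $a_{12}=a_{21}=-3$. Then $\gamma=\alpha_1+\alpha_2$ lies in $K$, and $p=(\Lambda_1,\Lambda_1,2\Lambda_1-\gamma)$ has $m_1(p)=m_2(p)=1$. A nilpotent module of dimension vector $\gamma$ has $S_2$ as a submodule or as a quotient, so $p\notin\mathcal S$ by \eqref{e:ks}. On the other hand, $m_*p\in\mathcal S$. Hence neither $d$ nor $m_*$ can be $1$.\endd
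\end{ex}

\section{Narrow Modules and the Proof of Theorem \ref{t:glue}}\label{s:narrow}

In this section $A$ is wild and $J$ is a fixed subset of finite type.

\subsection{Periodic Modules and Connectors}
Graded modules $M=\bigoplus_{t\in\mathbb Z}M_t$ have finite-dimensional pieces, and arrows raise the degree by one. We write $M_{[s,t)}=M_{\ge s}/M_{\ge t}$. The graded dual is normalized by $(M^*)_t=(M_{-1-t})^*$, so that $(M^*)_{\ge0}=(M/M_{\ge0})^*$. For $c\ge2$, we say that $M$ is \emph{$c$-narrow} if
\begin{equation}\label{e:narrow}
\Pi_ny=M_{t+n}\quad\text{for all}\quad t\in\mathbb Z,\ \ 0\neq y\in M_t,\ \ n\ge c.
\end{equation}
This property passes to graded submodules and quotients. It also passes to the dual, since it says that no nonzero linear form on $M_{t+n}$ kills $\Pi_ny$. If all $M_t$ are nonzero, it suffices to check \eqref{e:narrow} for $n=c$, because that case implies $\Pi_1M_t=M_{t+1}$ for all $t$.

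\begin{lem}\label{l:periodic}
Let $Y$ be a finite-dimensional simple module which is not nilpotent. There are $\tau\ge1$ and a $\mathbb Z/\tau$-grading of $Y$ such that the periodic module $\tilde Y=\bigoplus_{t\in\mathbb Z}Y_{t\bmod\tau}$ is narrow.
\end{lem}

\begin{proof}
The paths of positive length span a nonzero ideal of $\End_{\mathbb C}(Y)$, hence all of it. Evaluating a multilinear central polynomial \cite{for} at suitable paths, we find $n>0$ and $\pi\in\Pi_n$ acting as the identity on $Y$. For $z\in\mathbb C^\times$, let $Y^z$ be obtained by multiplying all arrows by $z$. As $\pi$ acts on $Y^z$ by $z^n$, the $z$ with $Y^z\cong Y$ are the $\tau$-th roots of unity for some divisor $\tau$ of $n$. For a primitive one, choose an isomorphism $Y\to Y^z$ whose $\tau$-th power is the identity. Its eigenspaces give the grading.

Let $0\ne y\in\tilde Y_t$. As subspaces of $Y$, we have $\Pi_ky=\pi\Pi_ky\subseteq\Pi_{k+n}y$. Equality holds for some $k\le n\dim Y$, and then for all larger $k$. The eventual values form a nonzero $\mathbb Z/n$-graded submodule of $\bigoplus_{s\in\mathbb Z/n}Y_{s\bmod\tau}$. Under the shift by $\tau$, the latter module splits into $n/\tau$ eigenspaces, which are pairwise nonisomorphic simple modules $Y^z$. The operator defining the $\mathbb Z/n$-grading permutes them transitively. So there is no proper nonzero graded submodule, and \eqref{e:narrow} holds with $c=n\dim Y$.
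\end{proof}

Note that one period of $\tilde Y$ has dimension vector exactly $\dimv Y$. A \emph{connector} from $\tilde Y$ to $\tilde Y'$ is a narrow module which coincides with $\tilde Y$ in all sufficiently small degrees and with a shift of $\tilde Y'$ in all sufficiently large degrees.

\begin{lem}\label{l:connector}
If $Y$ and $Y'$ are as in Lemma \ref{l:periodic} and $(\dimv Y,\dimv Y')<0$, there is a connector from $\tilde Y$ to $\tilde Y'$.
\end{lem}

\begin{proof}
Let $n$ be a common period and let both modules be $c$-narrow. For $s\in\mathbb Z$, consider the version of $\mathcal C^\bullet(\tilde Y,\tilde Y')$ whose $k$-cochains are finite sums of maps $\tilde Y_t\to\tilde Y'_{t+s+k}$. It is a complex of free $\mathbb C[z^{\pm1}]$-modules of finite rank, where $z$ shifts $t$ by $n$. The sum of its Euler characteristics over $0\le s<n$ is $(\dimv\tilde Y_{[0,n)},\dimv\tilde Y'_{[0,n)})<0$. So $H^1$ has positive rank for some $s$, and after shifting $\tilde Y'$ we may take $s=0$. Choose a cocycle which does not become a coboundary over $\mathbb C((z))$. It defines a graded extension
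\begin{equation*}
0\to\tilde Y'\to F\to\tilde Y\to0
\end{equation*}
which coincides with the direct sum outside finitely many degrees.

Choose $t_0$ smaller than those degrees and let $F'\subseteq F$ be generated by the $\tilde Y_t$ with $t\le t_0$. It maps onto $\tilde Y$. If $F'\cap\tilde Y'$ were zero, $F'$ would be the graph of a $0$-cochain vanishing in degrees $\le t_0$, and the cocycle would be a coboundary over $\mathbb C((z))$. Hence $F'$ meets $\tilde Y'$. By narrowness, there is $t_1>t_0$ such that $F'_{\ge t_1}=\tilde Y_{\ge t_1}\oplus\tilde Y'_{\ge t_1}$ as modules.

Let $F''$ be the sum of the graded submodules of $F'$ which lie in $\tilde Y$ in all large degrees, and set $M=F'/F''$. Then $M_{\ge t_1}=\tilde Y'_{\ge t_1}$. A nonzero element of $F'_t$ with $t\le t_0-c$ generates $F'_{\ge t+c}$. So $M$ coincides with $\tilde Y$ in these degrees, and \eqref{e:narrow} holds there. Finally, by the definition of $F''$, a nonzero element of $M_t$ with $t\le t_1$ generates a nonzero element of $M_{t_1}$, and hence all of $M_{\ge t_1+c}$. Thus $M$ is $(t_1-t_0+2c)$-narrow.
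\end{proof}

\subsection{Tracks and Their Ends}\label{ss:tracks}
Let $0\ne\gamma\in K\cap Q$ have connected support. By \cite[Theorems 1.2 and 8.1]{cb01}, one of the following holds:
\begin{itemize}
\item $\gamma$ is a multiple of the null root $\delta$ of an affine subdiagram, and $\delta$ is the dimension vector of a simple module;
\item every $n\gamma$ with $n\ge2$ is the dimension vector of a simple module.
\end{itemize}
These simple modules are not nilpotent. The extremal rays of $K$ have connected support, and the lattice points in the interior of $K$ generate $Q$. So we can fix simple modules $Y_1,\dots,Y_q$ whose dimension vectors generate $K$ as a cone and $Q$ as a group. It follows that, for some $\kappa_*\in Q$,
\begin{equation}\label{e:conductor}
Q\cap(\kappa_*+K)\subseteq\textstyle\sum_a\mathbb Z_{\ge0}\dimv Y_a.
\end{equation}

The vector $2\sum_{w\in W_J}w\gamma^\circ$ has full support, vanishes on $h_j$ for $j\in J$, and is negative on the other $h_i$. Fix a simple module $Y$ with this dimension vector and let $\tau$ be the period of $\tilde Y$. Since $(\dimv Y,\dimv Y_a)<0$, we can fix connectors in both directions between $\tilde Y$ and each $\tilde Y_a$. The preprojective algebra of $J$ is finite-dimensional. Choose $c\ge2$ larger than its Loewy length and such that all these periodic modules and connectors are $c$-narrow.

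We now splice the connectors into a graded module which coincides with $\tilde Y$ in the degrees $-t_*\le t<t_*$, where $t_*=3c+\tau$. As the degree increases, it runs through stretches of $\tilde Y_1,\tilde Y,\tilde Y_2,\dots,\tilde Y_q$ and ends with an infinite stretch of $\tilde Y$. It does the same as the degree decreases. We take all stretches longer than $c$ and fix one such module. A \emph{track} is a module obtained from it by inserting any numbers of complete periods into the $2q$ stretches of the $\tilde Y_a$. The relations of $\Pi$ and narrowness can be checked on $c+1$ consecutive degrees, so every track is a $c$-narrow module. Duals of tracks have the same shape, so the arguments below apply to them as well.

\begin{lem}\label{l:local}
There is $c_1\ge c$ with the following property. Let $\lambda\in\mathcal P$ and let $F$ be a graded submodule of a track, with degrees bounded below. Suppose that the degrees in $[t-c_1,t)$ belong to a stretch of $\tilde Y$ and that $F$ coincides with the track in these degrees. Then restriction is an isomorphism
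\begin{equation*}
\Ext^1(F/F_{\ge t},E(\lambda))\to\Ext^1(F_{[t-c_1,t)},E(\lambda)).
\end{equation*}
\end{lem}

\begin{proof}
The convex cone $Z=\{\beta\in\mathbb RQ:(\eta,\beta)\ge0\text{ for all }\eta\in WP^+\}$ is $W$-stable, and it contains $K$ by \eqref{e:K}. Hence $\dimv Y$ lies in its interior, on which every $\lambda\in\mathcal P$ is strictly positive.

By \eqref{e:quot}, we must show that the image $V$ of any homogeneous map $N(\lambda)\to F/F_{\ge t}$ lies in degrees $\ge t-c_1$. Suppose its lowest degree $s$ is smaller. Then $V$ coincides with the track in the degrees of $[s+c,t)$. The number of connectors in a track is fixed, so
\begin{equation*}
\dimv V=\lfloor c_1/\tau\rfloor\dimv Y+\kappa+\beta,
\end{equation*}
where $\kappa\in K$ and $\beta$ lies in a bounded set which is independent of $c_1$, $\lambda$, $V$, and the track. For large $c_1$, all such vectors are interior to $Z$. Then $(\lambda,\dimv V)>0$, contradicting Lemma \ref{l:extremal}(b).
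\end{proof}

\begin{lem}\label{l:ends}
There is $\kappa_0\in Q$ with the following property. For $\lambda,\mu\in\mathcal P$ and $\kappa_1,\kappa_2\in Q\cap(\kappa_0+K)$, there is a finite-dimensional $c$-narrow module $M$ which coincides with $\tilde Y$ in the degrees $-t_*\le t<t_*$ and satisfies
\begin{equation*}
\dimv M_{\ge0}=\kappa_1,\qquad\dimv M/M_{\ge0}=\kappa_2,\qquad M\hookrightarrow E(\lambda),\qquad M^*\hookrightarrow E(\mu).
\end{equation*}
\end{lem}

\begin{proof}
Set $l=c_1+2c$. By Lemma \ref{l:local} and periodicity, $\ext^1(-,E(\lambda))$ has the same value on $\tilde Y_{[0,l+\tau)}$ and on $\tilde Y_{[0,l)}$. So \eqref{e:quot} gives
\begin{equation*}
\hom(\tilde Y_{[0,l+\tau)},E(\lambda))-\hom(\tilde Y_{[0,l)},E(\lambda))=(\lambda,\dimv Y)>0.
\end{equation*}
Hence some homogeneous map $\tilde Y_{[0,l+\tau)}\to E(\lambda)$ is nonzero in degrees $\ge l$. By narrowness, it is injective in degrees $\le l-c$. Its image $H$ is therefore a graded quotient of $\tilde Y_{[0,l+\tau)}$ which embeds in $E(\lambda)$ and coincides with $\tilde Y$ in the degrees $0,\dots,c_1+c$. In the same way, $\tilde Y^*$ and $\mu$ give a module $H'\subseteq E(\mu)$.

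Cut a track at fixed places of its two infinite stretches, so as to obtain a graded subquotient $M$ such that $M$ ends with a shift of $H$ and $M^*$ ends with a shift of $H'$. Then
\begin{equation*}
\dimv M_{\ge0}=\beta_0+\dimv H+\textstyle\sum_an_a\dimv Y_a,
\end{equation*}
where $\beta_0$ is fixed and the $n_a\ge0$ are at our disposal. A similar formula, with independent coefficients, holds for $M/M_{\ge0}$. The vectors $\dimv H$ and $\dimv H'$ lie in a finite set independent of $\lambda$ and $\mu$. By \eqref{e:conductor}, the required dimension vectors can be achieved if $\kappa_0$ is a large multiple of $\gamma^\circ$.

Let $H=M_{\ge s}$ and $t=s+c_1$. The obstruction to extending the embedding $M_{\ge t}\subseteq H\hookrightarrow E(\lambda)$ to $M$ lies in $\Ext^1(M/M_{\ge t},E(\lambda))$. Its restriction to $M_{[s,t)}$ vanishes, so it is zero by Lemma \ref{l:local}. Since $M_{t+c}\ne0$, narrowness shows that the socle of $M$ lies in $M_{\ge t}$. The extended map is therefore injective. The same argument applies to $M^*$.
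\end{proof}

\subsection{One-Sided Extensions}
Let $j\in J$. The complex $\mathcal C^\bullet(S_j,Y)$ is exact by \eqref{e:cb}, since $Y$ is simple and $(\alpha_j,\dimv Y)=0$. Taking graded pieces, we see that $\mathcal C^\bullet(S_j,\tilde Y)$ is exact. Write $\chi_j(V)$ for the Euler characteristic of $\mathcal C^\bullet(S_j,V)$ whenever its cohomology is finite-dimensional, and set
\begin{equation*}
\epsilon_j=\chi_j(\tilde Y_{\ge0})=-\chi_j(\tilde Y/\tilde Y_{\ge0}).
\end{equation*}
Graded duality preserves $\chi_j$, so replacing $\tilde Y$ by $\tilde Y^*$ changes the sign of $\epsilon$. With this $\epsilon$ and the above $\kappa_0$, let $\lambda,\mu,\kappa_1,\kappa_2,R$ be as in Theorem \ref{t:glue}, and let $M$ be given by Lemma \ref{l:ends}.

\begin{lem}\label{l:attach}
There is a cocycle $a\in\mathcal C^1(R,M)$, with values in $M_{\ge2c}$, which defines an extension embedding in $E(\lambda)$. There is a cocycle $b\in\mathcal C^1(M,R)$, vanishing on $M_{\ge-2c}$, which defines an extension whose dual embeds in $E(\mu)$.
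\end{lem}

\begin{proof}
By duality it suffices to construct $a$. Regard $M$ as a submodule of $E(\lambda)$. Let $N\subseteq M$ be generated by the components of $M_{\ge2c}$ at the vertices outside $J$, and define $\tilde N\subseteq\tilde Y$ in the same way. Every period of $\tilde Y$ has such a component, so $M_{\ge t_*}\subseteq N\subseteq M_{\ge2c}$.

Let $j\in J$. We have $\Hom(N,S_j)=0$ by construction and $\Hom(N(\lambda),S_j)=0$ by Lemma \ref{l:extremal}(b). Hence \eqref{e:quot} gives
\begin{equation}\label{e:EN}
\Ext^1(S_j,E(\lambda)/N)=0,\qquad\hom(S_j,E(\lambda)/N)=(\lambda-\dimv N)(h_j).
\end{equation}
The last map of $\mathcal C^\bullet(S_j,\tilde N)$ is surjective and $\mathcal C^\bullet(S_j,\tilde Y)$ is exact. So $\mathcal C^\bullet(S_j,\tilde Y/\tilde N)$ has cohomology only in degree zero. By narrowness, the socles of $M/N$ and $\tilde Y/\tilde N$ lie in nonnegative degrees, where the two modules coincide. Thus
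\begin{equation*}
\hom(S_j,M/N)=\chi_j(\tilde Y/\tilde N)=-\epsilon_j+(\kappa_1-\dimv N)(h_j).
\end{equation*}
Subtracting this from \eqref{e:EN} and using \eqref{e:R}, we get
\begin{equation*}
\hom(S_j,E(\lambda)/N)-\hom(S_j,M/N)=(\lambda-\kappa_1)(h_j)+\epsilon_j\ge\hom(S_j,R).
\end{equation*}
So the socle of $R$ can be embedded in $E(\lambda)/N$ in such a way that it meets $M/N$ trivially. By \eqref{e:EN}, this map extends to $R$. The resulting map $R\oplus M/N\to E(\lambda)/N$ is injective on the socle, hence injective. Let $N^+\subseteq E(\lambda)$ be the preimage of $R$. Then $M+N^+$ is an extension of $R$ by $M$, and an $I$-graded linear section of $N^+\to R$ gives a cocycle with values in $N$.
\end{proof}

\subsection{Proof of Theorem \ref{t:glue}}
We deform $V=M\oplus R$ in the directions $a$ and $b$ simultaneously. Grade the vector space $R$ by splitting its radical filtration, so that it lies in the degrees $0,\dots,c-1$. The structure maps $x$ of $V$ raise the degree by at least one. Their degree one parts define the graded module $V'=M\oplus\operatorname{gr}R$.

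We claim that $V'$ has no nonzero endomorphism of degree $-n$ for $n\ge c$. A nonzero graded submodule of $M$ reaches one of the last $c$ degrees of $M$, by narrowness. The image of a map $M\to M$ or $\operatorname{gr}R\to M$ of degree $-n$ does not reach them, so it is zero. A map $M\to\operatorname{gr}R$ of degree $-n$ kills $M_t$ for all $t\le0$, and these spaces generate $M$. Maps $\operatorname{gr}R\to\operatorname{gr}R$ of degree $-n$ vanish for degree reasons. This proves the claim.

Let $\mathcal C^k_{\ge n}$ be the space of $k$-cochains of $\mathcal C^\bullet(V,V)$ which raise the degree by at least $n$. By the claim and duality, the differential $\mathcal C^1(V',V')\to\mathcal C^2(V',V')$ is surjective onto each homogeneous component of degree $n\ge c$. It is the leading part of the differential $d_x$ for $V$. Hence
\begin{equation}\label{e:surj}
d_x:\mathcal C^1_{\ge n-1}\to\mathcal C^2_{\ge n}\quad\text{is surjective for}\quad n\ge c.
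\end{equation}

We look for a polynomial $y(s,t)=\sum_{k+l\ge1}s^kt^ly_{kl}$ satisfying
\begin{equation*}
r(x+y)=d_xy+r(y)=0,\qquad y_{kl}\in\mathcal C^1_{\ge(k+l)(c-1)+1}.
\end{equation*}
Set $y_{10}=a$ and $y_{01}=b$, which are cocycles in $\mathcal C^1_{\ge c}$. Since $r(a)=r(b)=0$, we can take $y_{k0}=y_{0k}=0$ for $k\ge2$. For the other pairs, the coefficient of $s^kt^l$ in $r(y)$ involves only earlier terms and lies in $\mathcal C^2_{\ge(k+l)(c-1)+2}$. So \eqref{e:surj} provides $y_{kl}$. The process stops because $V$ is finite-dimensional.

Thus $x+y(s,t)$ is a family of module structures on $V$ parametrized by $\mathbb C^2$. They are nilpotent, since they raise the degree. By Lemma \ref{l:attach}, the module at $(1,0)$ embeds in $E(\lambda)$ and the dual of the module at $(0,1)$ embeds in $E(\mu)$. By Lemma \ref{l:extremal}(c), a general member of the family has both properties.\qed

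\section{Nonvanishing Proofs}\label{s:proofs}

\subsection{A Canonical Parabolic Subgroup}\label{ss:parabolic}
Since $\mathbb C$ is uncountable, we can fix $k\in U^2$ for which Proposition \ref{p:kleiman} holds for all $u,v,w$. For a triple $p$ and a point $z\in G/B$ of position $(u,v,w)$, set
\begin{equation*}
\beta(z)=\beta_p(z)=u^{-1}\lambda+v^{-1}\mu-w^{-1}\nu\in Q.
\end{equation*}
Let $G_J\supseteq B$ be the parabolic subgroup with Weyl group $W_J$. The coordinate $\beta(z)_i$ depends only on the image $z_i$ of $z$ in $G/G_{I\setminus\{i\}}$.

\begin{lem}\label{l:beta}
We have $m_i(p)=\inf_z\beta(z)_i$. Moreover, $\beta(g\dot yB)\ge y^{-1}\beta(gB)$ for all $g\in G$ and $y\in W$.
\end{lem}

\begin{proof}
If $n^w_{u,v}\ne0$, some point has position $(u,v,w)$. Conversely, let $z$ have position $(u,v,w)$, and choose a minimal $w'\le w$ for which $k_1^{-1}X^u\cap k_2^{-1}X^v$ meets $C_{w'}$. This intersection is closed in $X_{w'}$ and lies in an affine space, so it is finite. Hence $n^{w'}_{u,v}\ne0$. Since $w'^{-1}\nu\ge w^{-1}\nu$, the first statement follows.

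Let $gB$ have position $(u,v,w)$. Then $u^{-1}\lambda$ is the largest weight of $V(\lambda)$ on which $\xi\circ k_1g$ is nonzero, and similarly for $v^{-1}\mu$. Also, $w^{-1}\nu$ is the smallest weight occurring in $g^{-1}v_\nu$. Replacing $g$ by $g\dot y$ applies $y^{-1}$ to these three sets of weights. This gives the second statement.
\end{proof}

Suppose all $m_i(p)\ge0$. The set of $\gamma\in K$ with $\gamma_i\le m_i(p)$ for all $i$ is compact and closed under coordinatewise maximum. So it has a largest element, which we denote by $\gamma(p)$.

\begin{prop}\label{p:parabolic}
Let $p$ be a triple with all $m_i(p)\ge0$, let $\gamma=\gamma(p)$, and let $J\subseteq I$ contain every $i$ with $\gamma(h_i)=0$. There are $u,v,w\in W^J$ with $n^w_{u,v}=1$ such that $(\lambda',\mu',\nu')=(u^{-1}\lambda,v^{-1}\mu,w^{-1}\nu)$ satisfies
\begin{equation}\label{e:defect}
\lambda'+\mu'-\nu'-\gamma\in\mathbb RQ_J.
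\end{equation}
If $J$ is of finite type, then also
\begin{equation}\label{e:levi}
a^{-1}\lambda'+b^{-1}\mu'-c^{-1}\nu'\ge\gamma\quad\text{for all}\quad a,b,c\in W_J\ \text{ with }\ n^c_{a,b}\ne0.
\end{equation}
\end{prop}

\begin{proof}
Let $i\notin J$. Then $\gamma+t\alpha_i\in K$ for small $t>0$, so $\gamma_i=m_i(p)$ by maximality. Call $z$ \emph{$i$-optimal} if $\beta(z)_i=\gamma_i$. Such points exist, because the values are integers. If $y\notin W_{I\setminus\{i\}}$, then $y\ge s_i$, and \eqref{e:bruhat} gives
\begin{equation}\label{e:strict}
\gamma(yx_i)\ge\gamma(s_ix_i)=\gamma(x_i)-\gamma(h_i)>\gamma(x_i).
\end{equation}

Let $\Sigma\subseteq I\setminus J$ and $l\notin J$. Suppose $z$ is $i$-optimal for all $i\in\Sigma$ and $z'$ is $l$-optimal. Put $x=\sum_{i\in\Sigma}x_i$. By the Bruhat decomposition and the convexity of the Tits cone, we can write $z=g\dot yB$ and $z'=g\dot y'B$ with $yx+y'x_l$ dominant. By Lemma \ref{l:beta},
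\begin{equation*}
\gamma(x)+\gamma(x_l)=\beta(z)(x)+\beta(z')(x_l)\ge\beta(gB)(yx+y'x_l)\ge\gamma(yx)+\gamma(y'x_l).
\end{equation*}
By \eqref{e:strict}, this forces $y\in W_{I\setminus\Sigma}$ and $y'\in W_{I\setminus\{l\}}$. So $gB$ is $i$-optimal for all $i\in\Sigma\cup\{l\}$. By induction, some point $z$ is $i$-optimal for every $i\notin J$. Taking $\Sigma=\{l\}$, we also see that all $l$-optimal points have the same image $z_l$. Hence the points which are optimal for all $i\notin J$ form a single fiber of $G/B\to G/G_J$.

Let $u,v,w\in W^J$ represent the cosets of the position of $z$. The cell $C_w$ meets this fiber in exactly one point, which lies in $k_1^{-1}X^u\cap k_2^{-1}X^v$. By Proposition \ref{p:kleiman}, there are points of position $(u,v,w)$. Any such point is optimal for all $i\notin J$, so it is the point just found. Thus $n^w_{u,v}=1$, and \eqref{e:defect} holds.

Let $gB$ be this point and let $J$ be of finite type, with Levi subgroup $L$. Write $k_1g\in B^-\dot ub_1$ and $k_2g\in B^-\dot vb_2$ with $b_1,b_2\in B$. We identify $G_J/B$ with the flag variety of $L$. If $n^c_{a,b}\ne0$, any translates of the three corresponding Schubert varieties of $L$ meet. So there is $g'\in L$ with
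\begin{equation*}
b_1g'B\in C^{a'},\qquad b_2g'B\in C^{b'},\qquad g'B\in C_{c'},
\end{equation*}
where $a'\ge a$, $b'\ge b$, and $c'\le c$ lie in $W_J$. Since $u,v,w\in W^J$, the point $gg'B$ has position $(ua',vb',wc')$. The weights $\lambda',\mu',\nu'$ are dominant for $L$. By \eqref{e:bruhat}, the left side of \eqref{e:levi} is at least $\beta(gg'B)\ge\gamma$.
\end{proof}

\subsection{From Modules to Highest-Weight Vectors}
The next proposition uses the birationality expressed by $n^w_{u,v}=1$, as the reduction theorems of \cite{res,kr} do. Here, however, $p$ need not lie on a face of the cone.

\begin{prop}\label{p:extend}
Let $p$ be a triple, let $n^w_{u,v}=1$, and set $(\lambda',\mu',\nu')=(u^{-1}\lambda,v^{-1}\mu,w^{-1}\nu)$. If $\mathcal H(\lambda',\mu',\lambda'+\mu'-\nu')\ne0$, then $p\in\mathcal S$.
\end{prop}

\begin{proof}
Let $f$ be a nonzero element of this space. There is $F\in V(\lambda)\otimes V(\mu)$ of weight $\nu'$ such that
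\begin{equation*}
(\xi\dot ug_1\otimes\xi\dot vg_2)(F)=f(g_1g_2^{-1})\quad\text{for all}\quad g_1,g_2\in U.
\end{equation*}
In this proof $k$ varies. Let $\Delta$ be as in Proposition \ref{p:kleiman}. For $\Delta(k)\neq0$, let $gB$ be the unique point of position $(u,v,w)$, and set
\begin{equation*}
\sigma(k)=\xi(\dot wg^{-1}v_\nu)\cdot(\xi k_1\otimes\xi k_2)(gF).
\end{equation*}
Write $k_1g\in B^-\dot ug_1$ and $k_2g\in B^-\dot vg_2$ with $g_1,g_2\in U$. Then $\sigma(k)$ is a nonzero multiple of $f(g_1g_2^{-1})$. Both factors of $\sigma(k)$ are unchanged when $g$ is multiplied on the right by $U$, and $T$ scales them by inverse characters. So $\sigma(k)$ is well defined. The point $gB$ depends rationally on $k$, so $\sigma$ is a rational function of finitely many coordinates. Multiplying $g$ on the left, we find
\begin{equation}\label{e:inv}
\sigma(k_1b,k_2b)=\sigma(k_1,k_2),\qquad\sigma(tk_1t^{-1},tk_2t^{-1})=t^{\lambda+\mu-\nu}\sigma(k_1,k_2)
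\end{equation}
for $b\in U$ and $t\in T$.

Let us check that $\sigma\neq0$. Let $\Omega\subseteq U^3$ be the principal open set of those $(g_1,g_2,b)$ for which $\dot ug_1\dot w^{-1}$ and $\dot vg_2\dot w^{-1}$ lie in $B^-U$. The conditions $k_1b\dot w\in B^-\dot ug_1$ and $k_2b\dot w\in B^-\dot vg_2$ define a morphism $k:\Omega\to U^2$, and $b\dot wB$ has position $(u,v,w)$ with respect to this $k$. Every $k$ with $\Delta(k)\ne0$ is in the image. Thus $\Delta(k)$ and $f(g_1g_2^{-1})$ are nonzero regular functions on $\Omega$. As $\Omega$ is irreducible, they are both nonzero at some point, and there $\sigma(k)\ne0$.

Finally, $X_w$ is the image of a finite product of copies of $SU(2)$, one for each letter of a reduced word of $w$. If we choose $g$ in this product, then $\xi(\dot wg^{-1}v_\nu)\,gF$ stays in a bounded subset of $V_1\otimes V_2$, for some finite-dimensional subspaces $V_1\subseteq V(\lambda)$ and $V_2\subseteq V(\mu)$. Therefore,
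\begin{equation*}
|\sigma(k)|\le\mathrm{const}\cdot\|\xi k_1|_{V_1}\|\cdot\|\xi k_2|_{V_2}\|.
\end{equation*}
A locally bounded rational function on an affine space is a polynomial. So $\sigma$ is a polynomial, and the estimate holds everywhere. On $V(\lambda)$, the form $\xi\exp(te_i)$ has degree at most $\lambda(h_i)$ in $t$. Hence so does $\sigma(\exp(te_i)k_1,k_2)$, and similarly for the second argument. By \eqref{e:T} and \eqref{e:inv}, the function $\sigma(\,\cdot\,,1)$ is a nonzero element of the space in \eqref{e:H}.
\end{proof}

\begin{lem}\label{l:phi}
Let $A$ be wild and $\lambda',\mu'\in WP^+$. If $M$ is nilpotent, $M\hookrightarrow E(\lambda')$, and $M^*\hookrightarrow E(\mu')$, then $\mathcal H(\lambda',\mu',\dimv M)\neq0$.
\end{lem}

\begin{proof}
By \cite[Section 12]{lus91}, each nilpotent module $M$ defines a function $\varphi_M\in\mathbb C[U]_{\dimv M}$. Its value on $e_{i_1}\cdots e_{i_n}$ is the Euler characteristic of the variety of composition series of $M$ with factors $S_{i_1},\dots,S_{i_n}$, listed from the submodule end. This function is nonzero: successively removing whole isotypic components of the socle gives a word whose variety is a product of flag varieties. Also $\check\varphi_M=\pm\varphi_{M^*}$. So it suffices to show that $\varphi_M\in\mathcal T(\lambda')$.

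Write $\lambda'=u^{-1}\lambda$ with $\lambda$ dominant, and let $M'\subseteq E(\lambda)$ be the preimage of $M$. By \eqref{e:T}, both $\varphi_{M'}$ and $\varphi_{N(\lambda')}$ lie in $\mathcal T(\lambda)$. Choose a monomial $e$ in the $e_i$ with $\varphi_{N(\lambda')}(e)\ne0$. The weight space $V(\lambda)_{\lambda'}$ is a line, so $\xi e$ is a nonzero multiple of $\xi\dot u$. Hence $y\mapsto\varphi_{M'}(ey)$ belongs to $\mathcal T(\lambda')$. Since $N(\lambda')$ is the only submodule of $M'$ with its dimension vector, $\varphi_{M'}(ey)=\varphi_{N(\lambda')}(e)\varphi_M(y)$.
\end{proof}

\subsection{Proof of Theorem \ref{t:margin}}
We begin with a lemma in finite type. It involves no root lattice condition.

\begin{lem}\label{l:round}
Let $A$ be of finite type and $D\ge0$. There is a finite set $\Phi\subseteq P$ with the following property. If $\lambda,\mu,\nu\in P^+$ and $m_i(\lambda,\mu,\nu)\ge-D$ for all $i$, then $(\lambda+\eta_1,\mu+\eta_2,\nu)\in\mathcal S$ for some $\eta_1,\eta_2\in\Phi$.
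\end{lem}

\begin{proof}
By Theorem \ref{t:known}(c) and Hoffman's error bound for linear inequalities \cite{hof}, $(\lambda,\mu,\nu)$ is at bounded distance from the cone spanned by $\mathcal S$. So it differs by at most a fixed integer $D_1$, in each coordinate, from a combination $\sum c_kp_k$ of the generators of $\mathcal S$ with $c_k\in\mathbb Z_{\ge0}$. Replace each $c_k$ by $\max(c_k-D_1,0)$. The result $(\lambda_1,\mu_1,\nu_1)\in\mathcal S$ is still at bounded distance. Each coordinate of the third weight has either dropped by at least $D_1$ or become zero. Hence $\nu-\nu_1$ is dominant, and we can add $(\nu-\nu_1,0,\nu-\nu_1)\in\mathcal S$.
\end{proof}

Now let $A$ be wild. Let $p$ be a triple with all $m_i(p)\ge0$ and with $\lambda,\mu$ not $W$-invariant, and set $\gamma=\gamma(p)$.

\begin{lem}\label{l:gap}
For every $D\ge0$ there is $D'>D$, independent of $p$, such that $p\in\mathcal S$ whenever some $J$ of finite type satisfies
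\begin{equation*}
\gamma(h_j)\ge-D\ \ (j\in J),\qquad\gamma(h_i)<-D'\ \ (i\notin J),\qquad\gamma_i\ge D'\ \ (i\in I).
\end{equation*}
\end{lem}

\begin{proof}
We may fix $J$. Below, ``bounded'' means bounded in terms of $A$ and $D$. Let $\mathcal S_J$ be the semigroup of the semisimple Lie algebra with diagram $J$, whose weights we identify with elements of $\mathbb Z^J$. Take $\kappa_0$ and $\epsilon$ from Theorem \ref{t:glue}, and $(\lambda',\mu',\nu')$ from Proposition \ref{p:parabolic}.

By \eqref{e:defect}, the two sides of \eqref{e:levi} differ by an element of $\mathbb RQ_J$. Evaluate them at the fundamental coweights of this semisimple algebra, on which $\gamma$ is bounded. We see that Lemma \ref{l:round} applies, so there are bounded $\eta_1,\eta_2\in\mathbb Z^J$ with
\begin{equation*}
(\lambda'|_J+\eta_1,\ \mu'|_J+\eta_2,\ \nu'|_J)\in\mathcal S_J.
\end{equation*}
Set $\kappa_1=\kappa_0+n\gamma^\circ$ and $\zeta=\epsilon-\kappa_1|_J-\eta_1$, and let $\zeta^*$ denote the dual weight. We choose a bounded integer $n\ge0$ so large that $\zeta$ is dominant and
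\begin{equation}\label{e:large}
\zeta^*+\eta_2+\epsilon+\kappa_0|_J\in\mathbb Z_{\ge0}^J.
\end{equation}
Put $\zeta_1=\lambda'|_J+\eta_1+\zeta$ and $\zeta_2=\mu'|_J+\eta_2+\zeta^*$. Since $(\zeta,\zeta^*,0)\in\mathcal S_J$, we have $(\zeta_1,\zeta_2,\nu'|_J)\in\mathcal S_J$. Let $R$ be a module supported on $J$ which corresponds to this triple as in \eqref{e:ks}, and define
\begin{equation*}
\kappa_2=\lambda'+\mu'-\nu'-\kappa_1-\dimv R\in Q.
\end{equation*}
Using $(\dimv R)|_J=\zeta_1+\zeta_2-\nu'|_J$, we find
\begin{equation*}
\kappa_2|_J=-\zeta^*-\eta_2-\epsilon,\qquad\zeta_1=(\lambda'-\kappa_1)|_J+\epsilon,\qquad\zeta_2=(\mu'-\kappa_2)|_J-\epsilon.
\end{equation*}
In particular, \eqref{e:R} holds for $\lambda'$ and $\mu'$.

By \eqref{e:defect}, the vector $\kappa_1+\kappa_2-\gamma$ lies in $\mathbb RQ_J$. Its values on the $h_j$, $j\in J$, are bounded, and the Cartan matrix of $J$ is invertible. Hence $\kappa_2-\kappa_0-\gamma$ is bounded. If $D'$ is large, it follows that $\kappa_2-\kappa_0\ge0$ and $(\kappa_2-\kappa_0)(h_i)\le0$ for $i\notin J$. The last inequality also holds for $i\in J$, by \eqref{e:large}. Thus $\kappa_2\in\kappa_0+K$.

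Theorem \ref{t:glue} now gives a nilpotent module $M$ of dimension vector $\lambda'+\mu'-\nu'$ with $M\hookrightarrow E(\lambda')$ and $M^*\hookrightarrow E(\mu')$. By Lemma \ref{l:phi} and Proposition \ref{p:extend}, $p\in\mathcal S$.
\end{proof}

We can now finish the proof. Set $D_0=0$ and $D_{s+1}=D_s'$. There is $s\le|I|$ such that none of the numbers $-\gamma(h_i)$ lies in $(D_s,D_{s+1}]$. Let $J=\{j:\gamma(h_j)\ge-D_s\}$. If all $m_i(p)\ge m_*$, the maximality of $\gamma$ gives $\gamma\ge m_*\gamma^\circ/\max_i\gamma^\circ_i$. So we can make $\min_i\gamma_i$ as large as we wish by taking $m_*$ large. By Lemma \ref{l:gap}, it only remains to see that $J$ is then of finite type.

For each connected $J_1\subseteq I$ of infinite type, \cite[Theorem 4.3]{kac} provides $h=\sum_{j\in J_1}c_jh_j$, with positive integers $c_j$, such that $\alpha_i(h)\le0$ for all $i\in I$. Since $A$ is indecomposable and not affine, one of these inequalities is strict. If $J_1\subseteq J$, we get
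\begin{equation*}
\min_i\gamma_i\le-\gamma(h)\le D_{|I|}\textstyle\sum_jc_j.
\end{equation*}
There are finitely many $J_1$, so this is impossible for large $m_*$.\qed

\subsection{Proof of Theorem \ref{t:sat}}
Assume first that $A$ is symmetric, and use induction on $|I|$. By Section \ref{ss:mult}, we may assume that $A$ is indecomposable. Symmetric affine matrices are untwisted, so by Theorem \ref{t:known}(d) we may assume that $A$ is wild. Let $d$ be a common multiple of $m_*$ and of saturation factors for all the subdiagrams $I\setminus\{l\}$.

Let $p$ be a triple with $Np\in\mathcal S$, so that all $m_i(p)\ge0$. If $\lambda$ or $\mu$ is $W$-invariant, the tensor product is simple, so $\nu=\lambda+\mu$ and $p\in\mathcal S$. If neither is invariant and all $m_i(p)\ge1$, then $dp\in\mathcal S$ by Theorem \ref{t:margin}.

There remains the case in which $m_i(p)=0$ for some $i$. Choose $z$ with $\beta_p(z)_i=0$. Set
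\begin{equation*}
p^\circ=(0,0,-\gamma^\circ),\qquad b=\beta_{p^\circ}(z)_i,\qquad p_1=np+p^\circ,
\end{equation*}
where $n>2^{|I|}b$ is an integer. By \eqref{e:K}, the vector $\gamma=\gamma(p_1)$ is defined and satisfies $\gamma\ge\gamma^\circ$. Moreover, $\gamma_i\le m_i(p_1)\le b$. Since $\gamma\ne0$, there are vertices $l$ with $\gamma(h_l)<0$. Choose one as close as possible to $i$ in the Dynkin diagram. If $\gamma(h_j)=0$, each neighbor $j'$ of $j$ has $\gamma_{j'}\le2\gamma_j$. Hence $\gamma_l\le2^{|I|}b<n$.

Apply Proposition \ref{p:parabolic} to $p_1$ and $J=I\setminus\{l\}$. It gives $u,v,w\in W^J$ with $n^w_{u,v}=1$ and
\begin{equation*}
n\,(u^{-1}\lambda+v^{-1}\mu-w^{-1}\nu)_l+(w^{-1}\gamma^\circ)_l=\gamma_l<n.
\end{equation*}
Both coordinates on the left are nonnegative integers, so the first one vanishes. Theorem \ref{t:known}(b) then applies to every multiple of $p$. Thus $p'=(u^{-1}\lambda,v^{-1}\mu,w^{-1}\nu)$ is a triple for the Levi subalgebra, and $Np'$ has nonzero multiplicity. By induction so does $dp'$, and therefore $dp\in\mathcal S$.

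Now let $A$ be symmetrizable. We adapt the averaging argument of \cite{hs}. By \cite[Proposition 14.1.2]{lus}, $I$ is the set of orbits of an automorphism $\varsigma$ of a symmetric generalized Cartan matrix $\tilde A$, with no edges inside an orbit, such that $\alpha_i$ corresponds to $\sum_{j\in i}\tilde\alpha_j$. A triple $p$ determines a triple $\tilde p$ for $\tilde A$ as follows. We take $\tilde\lambda(\tilde h_j)=\lambda(h_i)$ and $\tilde\mu(\tilde h_j)=\mu(h_i)$ for $j\in i$, and we let $\tilde\lambda+\tilde\mu-\tilde\nu$ correspond to $\lambda+\mu-\nu$. By the folding theorem for crystals (\cite[Theorem 14.4.9]{lus}; see also \cite{ns}), $\mathcal B(p)$ is in bijection with the set of $\varsigma$-fixed elements of $\mathcal B(\tilde p)$.

Let $\tilde d$ be a saturation factor for $\tilde A$ and let $o$ be the order of $\varsigma$. We show that $o\tilde d$ is a saturation factor for $A$. If $Np\in\mathcal S$, then $\mathcal B(N\tilde p)\ne\emptyset$, so there is $b\in\mathcal B(\tilde d\tilde p)$. The product
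\begin{equation*}
f=\prod_{s=0}^{o-1}f_{\varsigma^sb}
\end{equation*}
is a nonzero linear combination of the $f_{b'}$ with $b'\in\mathcal B(o\tilde d\tilde p)$.

List the vertices of $\tilde A$ orbit by orbit, and repeat the list to get an infinite sequence $j_1,j_2,\dots$. The string of a nonzero homogeneous function records the highest power of $\partial_{j_1}$ which does not kill it, then the highest power of $\partial_{j_2}$ which does not kill the result, and so on. Strings are additive on products, by the Leibniz rule. By Section \ref{ss:mult}, the string of $f_{b'}$ is the crystal string of $b'$, which determines $b'$. Moreover, the string of a linear combination is the lexicographically largest string of its terms.

The crystal operators belonging to one orbit commute. So applying $\varsigma$ to a crystal element just permutes the entries of its string within each block of the list. It follows that the string of $f$ is invariant under this permutation. It is the string of some $b'\in\mathcal B(o\tilde d\tilde p)$, and this $b'$ is fixed by $\varsigma$. Hence $o\tilde dp\in\mathcal S$.\qed

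\end{document}
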